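\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}

\title{C*-Algebras Without Type II Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Glimm proved in 1961 that a separable C*-algebra which is not of type I has factor representations of types II and III. In 1966 Sakai removed separability from the statement about type III. We show (in ZFC) that it cannot be removed from the statement about type II: every C*-algebra embeds into a simple purely infinite C*-algebra with no type II representation.

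We also construct a simple C*-algebra of density continuum whose bidual is the direct sum of one type I factor and one type III factor. This is a counterexample to Naimark's problem which has exactly two factor representations up to quasi-equivalence.

More generally, any von Neumann algebra with separable predual can be prescribed, up to Morita equivalence, as the remaining summand of the bidual. It follows that the numbers of factor representations of types I, II and III of a simple C*-algebra can be any three countable cardinals of which the first and the last are nonzero.
\end{abstract}

\maketitle

\section{Introduction}

Several basic theorems on separable C*-algebras are now known to depend on separability in an essential way. Locally finite-dimensional algebras need not be approximately finite-dimensional (\cite{fk}), approximate units cannot always be chosen $\ll$-increasing (\cite{bk}), and an algebra with a unique irreducible representation need not be an algebra of compact operators (\cite{aw, openai, tanaka}). The last of these results, the negative solution of Naimark's problem, concerns one part of Glimm's characterization of type I C*-algebras. The present paper concerns another part of it.

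Recall that the \emph{type} of a representation $\pi$ of a C*-algebra $A$ is the type of the von Neumann algebra $\pi(A)''$, and that $\pi$ is a \emph{factor representation} if $\pi(A)''$ is a factor. All representations are understood to be nonzero. The quasi-equivalence classes of factor representations correspond to the minimal central projections of the bidual $A^{**}$. The algebra $A$ is \emph{of type I} if all its representations are of type I.

\begin{proposition}\label{glimm-sakai}
Suppose that a C*-algebra $A$ is not of type I.
\begin{enumerate}
\item \textup{(Glimm, \cite{glimm})} If $A$ is separable, then it has factor representations of type II and of type III.
\item \textup{(Sakai, \cite{sakai})} In any case $A$ has a factor representation of type III.
\end{enumerate}
\end{proposition}

This leaves the question whether every C*-algebra which is not of type I has a type II representation (see \cite[IV.1.5]{blackadar} for a discussion of Glimm's theorem without separability). For the Calkin algebra such a representation was obtained by Anderson and Bunce from the continuum hypothesis (\cite{ab}). To our knowledge the general question has not been answered, even under additional set-theoretic assumptions. Our first main result answers it negatively in ZFC.

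\begin{theorem}\label{main-embedding}
Every C*-algebra $A$ embeds into a simple, unital, purely infinite C*-algebra $B$ which has no type II representation. More precisely, $B^{**}$ is a direct sum of type I factors and of a single type III factor. If $A$ is exact, then $B$ can be taken exact.
\end{theorem}
\begin{proof} See Example \ref{ex-embedding}. \end{proof}

Every nonzero C*-algebra has an irreducible representation. So, by Sakai's theorem, an algebra which is not of type I has at least two quasi-equivalence classes of factor representations. This bound is attained.

\begin{theorem}\label{main-two}
There is a simple unital C*-algebra $C$ of density $2^\omega$ such that
\[C^{**}\cong \B(H)\oplus M,\]
where $H$ is a Hilbert space and $M$ is a type III factor. In particular, $C$ has exactly one irreducible representation up to unitary equivalence and exactly two factor representations up to quasi-equivalence.
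\end{theorem}
\begin{proof} Take $N=0$ in Example \ref{ex-prescribed}. \end{proof}

The algebra $C$ is a counterexample to Naimark's problem. The first such counterexample was constructed by Akemann and Weaver from Jensen's $\diamondsuit$ (\cite{aw}). Under the same hypothesis Farah and Hirshberg obtained simple nuclear algebras with any prescribed nonzero countable number of irreducible representations (\cite{fh}, see also \cite{cf}). Counterexamples in ZFC were found recently by Tanaka (\cite{tanaka}) and by OpenAI (\cite{openai}). These results count irreducible representations, whereas Theorem \ref{main-two} accounts for all representations. Both of the ZFC examples have tracial states, and so they have type II$_1$ factor representations.

The two summands in Theorem \ref{main-two} cannot be avoided, but there is much freedom in what may accompany them.

\begin{theorem}\label{main-prescribed}
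Let $N$ be a von Neumann algebra with separable predual, possibly zero. Every separable C*-algebra embeds into a simple unital C*-algebra $C$ of density $2^\omega$ such that
\[C^{**}\cong \B(H)\oplus M\oplus \widehat N,\]
where $H\neq 0$, $M$ is a type III factor, and $N\cong p\widehat Np$ for a projection $p\in\widehat N$ with central support $1$.
\end{theorem}
\begin{proof} See Example \ref{ex-prescribed}. \end{proof}

\begin{corollary}\label{triples}
For $k,l,m\in\{0,1,2,\dots,\omega\}$ the following are equivalent:
\begin{enumerate}
\item some simple C*-algebra which is not of type I has exactly $k$, $l$ and $m$ quasi-equivalence classes of factor representations of types I, II and III respectively,
\item $k\geq1$ and $m\geq 1$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have seen that (2) is necessary. For the converse apply Theorem \ref{main-prescribed} to a direct sum $N$ of $k-1$ factors of type I, $l$ factors of type II and $m-1$ factors of type III, all with separable preduals. Passing to a corner with central support $1$ changes neither the centre nor the types of the central summands.
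\end{proof}

Following \cite{bk, fk}, one may ask whether such phenomena occur on a separable Hilbert space. Here we have only a conditional result.

\begin{corollary}\label{ch}
If the continuum hypothesis holds, then $\B(\ell_2)$ contains a C*-subalgebra which is not of type I and has no type II representation.
\end{corollary}
\begin{proof}
Every C*-algebra of density $\omega_1$ embeds into the Calkin algebra (\cite[Theorem A]{fhv}). The preimage in $\B(\ell_2)$ of a copy of the algebra $C$ of Theorem \ref{main-two} has bidual $\B(\ell_2)\oplus C^{**}$.
\end{proof}

\begin{question}
Can the conclusion of Corollary \ref{ch} be proved in ZFC?
\end{question}

Theorem \ref{main-embedding} provides exact examples, but our method does not decide the following.

\begin{question}
Does every nuclear C*-algebra which is not of type I have a type II representation?
\end{question}

The idea of the construction is as follows. A type II representation yields a state whose GNS representation has a finite commutant without minimal projections. Given any state, one can freely adjoin an operator so that the canonical extension of the state has an infinite commutant. We do this transfinitely many times. The difficulty is that a state has many extensions other than the canonical one, and that the final algebra has states which were never considered. For pure states this is the point where $\diamondsuit$ is used in \cite{aw}. We show that for states with no atomic part no guessing is needed. Such a state is almost invariant under pinching by fine partitions of unity, and this forces it to be the canonical extension of its restriction to an earlier stage (Lemmas \ref{extension} and \ref{determined}). To obtain Theorem \ref{main-two} we then identify all irreducible representations in one further step, which leaves the rest of the bidual unchanged.

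Several of the tools come from earlier work. The one-step extension lives in a Toeplitz algebra of Pimsner (\cite{pimsner}, cf.\ \cite{kumjian}), and the adjoined operator is a generalized circular element of Shlyakhtenko (\cite{shl}). The averaging in Lemma \ref{estimate} is in the spirit of \cite{powers} and \cite{bc}. Unique extension of pure states across a free product appears in \cite{aww}. The device of letting each step of an iteration depend on countably many earlier steps, so that pure states are determined on separable subalgebras, is used in \cite{openai} (see the account in \cite[9.4.4]{xie}). The last step is Tanaka's construction from \cite{tanaka}, which we carry over from the CAR algebra to purely infinite algebras.

Section 2 collects facts about states and commutants. Section 3 describes the one-step extension and Section 4 its iteration. In Section 5 we identify irreducible representations. Section 6 contains the examples needed for Theorems \ref{main-embedding}, \ref{main-two} and \ref{main-prescribed}.

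Our general references are \cite{blackadar} and \cite{bo}. The density of a C*-algebra is the least cardinality of a norm dense subset. We write $A_+$ for the positive elements of $A$, and $\widetilde A$ for $A$ with a new unit adjoined. The GNS triple of a state $\varphi$ is $(\pi_\varphi,H_\varphi,\xi_\varphi)$, and the normal extension of $\varphi$ to the bidual is again called $\varphi$. If $B\subseteq T$, we regard $B^{**}$ as a subalgebra of $T^{**}$. In Sections 2--5 inclusions of unital C*-algebras are unital.

\section{Preliminaries}

\subsection{Diffuse states}

Let $B$ be a unital C*-algebra. The minimal projections of $B^{**}$ are the supports of the pure states of $B$. If $P$ is the support of a pure state $x$, then $PbP=x(b)P$ for all $b\in B$. The supremum $z$ of the minimal projections is central, and $B^{**}z$ is a direct sum of type I factors. We call $z$ the \emph{atomic projection}.

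\begin{definition}
Let $\varphi$ be a state on $B$ and $\varepsilon>0$.
\begin{enumerate}
\item $\varphi$ is \emph{diffuse} if it vanishes on every minimal projection of $B^{**}$, equivalently if $\varphi(z)=0$.
\item An \emph{$\varepsilon$-partition} for $\varphi$ consists of $a_1,\dots,a_n\in B_+$ such that
\[\sum_i a_i\leq 1,\qquad \max_i\varphi(a_i)\leq\varepsilon,\qquad \Big\|\varphi-\sum_i\varphi(a_i\,\cdot\,a_i)\Big\|\leq\varepsilon.\]
\item A subalgebra of $B$ \emph{partitions} $\varphi$ if it contains an $\varepsilon$-partition for $\varphi$ for every $\varepsilon>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{estimate}
Let $a_1,\dots,a_n$ be an $\varepsilon$-partition for a state $\varphi$ on $B$, and let $\chi$ be a state extending $\varphi$ to a C*-algebra $T\supseteq B$. Suppose that $v\in T$ and that $\theta$ is a positive functional on $B$ with $\|v^*av\|=\theta(a)$ for all $a\in B_+$. Then
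\[\sum_i\chi(a_ivv^*a_i)\leq\varepsilon\|\theta\|.\]
\end{lemma}
\begin{proof}
We have $a_ivv^*a_i\leq\|a_i^{1/2}v\|^2a_i=\theta(a_i)a_i$. So the sum is at most $\sum_i\theta(a_i)\varphi(a_i)\leq\varepsilon\theta(1)$.
\end{proof}

We will use the following result, \cite[Lemma 2.1]{hu}, which rests on a theorem of Haagerup and St{\o}rmer (\cite[Theorem 11.1]{hs}). On a $\sigma$-finite von Neumann algebra without minimal projections, every faithful normal state is a norm limit of faithful normal states whose centralizers have no minimal projections.

\begin{lemma}\label{partitions}
A state $\varphi$ on $B$ is diffuse if and only if $B$ partitions $\varphi$.
\end{lemma}
\begin{proof}
Suppose that $a_1,\dots,a_n$ is an $\varepsilon$-partition and that $P$ is the support of a pure state $x$. Lemma \ref{estimate} with $T=B^{**}$, $v=P$ and $\theta=x$ gives $\varphi(P)\leq\varepsilon+\sum_i\varphi(a_iPa_i)\leq2\varepsilon$. This proves one implication.

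Now let $\varphi$ be diffuse with support $e$. Then $eB^{**}e$ is $\sigma$-finite and has no minimal projections. By the result quoted above there are a normal state $\varphi'$ with support $e$ and projections $e_1,\dots,e_n$ in its centralizer such that $\|\varphi-\varphi'\|<\varepsilon/4$, $\sum_ie_i=e$ and $\varphi'(e_i)<\varepsilon/4$. As $\varphi'$ is invariant under the contraction $b\mapsto\sum_ie_ibe_i$, we get
\[\varphi(e_i)<\varepsilon/2\qquad\text{and}\qquad\Big\|\varphi-\sum_i\varphi(e_i\,\cdot\,e_i)\Big\|<\varepsilon/2.\]
By Kaplansky's density theorem, $\sum_{i=1}^n ie_i$ is the strong limit, in the universal representation, of a bounded net of self-adjoint elements $h_\nu\in B$. Put $f_i(t)=\max(0,1-|t-i|)$. Then $\sum_if_i(h_\nu)\leq1$ and $f_i(h_\nu)\to e_i$ strongly. Hence $f_1(h_\nu),\dots,f_n(h_\nu)$ is an $\varepsilon$-partition for all large $\nu$.
\end{proof}

\subsection{Conditional expectations}

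\begin{lemma}\label{expectation}
Let $E$ be a conditional expectation from $B$ onto a subalgebra $R$, and let $\varphi$ be a state on $B$ with $\varphi=\varphi\circ E$.
\begin{enumerate}
\item If $\varphi|R$ is diffuse, then $R$ partitions $\varphi$, and so $\varphi$ is diffuse.
\item Let $K$ be the closure of $\pi_\varphi(R)\xi_\varphi$. There is an injective unital $*$-homomorphism $\iota$ from the commutant of $\pi_\varphi(R)|K$ into $\pi_\varphi(B)'$ such that $\iota(t)|K=t$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\in R$ and $b\in B$ we have $\varphi(aba)=\varphi(aE(b)a)$. So an $\varepsilon$-partition for $\varphi|R$ is an $\varepsilon$-partition for $\varphi$, and (1) follows from Lemma \ref{partitions}.

For (2) we omit $\pi_\varphi$ and write $\xi=\xi_\varphi$. Note that $\langle b\eta,\zeta\rangle=\langle E(b)\eta,\zeta\rangle$ for $\eta,\zeta\in K$. Thus for $t$ in the commutant
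\[\|bt\xi\|=\|E(b^*b)^{1/2}t\xi\|=\|tE(b^*b)^{1/2}\xi\|\leq\|t\|\,\|b\xi\|.\]
So $\iota(t)b\xi=bt\xi$ defines an element of $\pi_\varphi(B)'$ which extends $t$. The operators $\iota(t)\iota(t')$ and $\iota(tt')$ agree on the cyclic vector $\xi$, so they are equal. Finally, for $b,c\in B$,
\[\langle\iota(t)b\xi,c\xi\rangle=\langle E(c^*b)t\xi,\xi\rangle=\langle E(c^*b)\xi,t^*\xi\rangle=\langle b\xi,\iota(t^*)c\xi\rangle.\qedhere\]
\end{proof}

\subsection{Peaked states and purely infinite algebras}\label{prelim-pi}

We call a pure state $x$ on $B$ \emph{peaked} if its support in $B^{**}$ is the strong limit of $(h^n)_n$ for some positive contraction $h\in B$. If $B$ is separable, then every pure state is peaked: let $1-h$ be a strictly positive contraction in the hereditary subalgebra $\{b: x(b^*b)=x(bb^*)=0\}$.

A unital C*-algebra $B\neq\C$ is simple and purely infinite if and only if for every nonzero $b\in B_+$ there is $a\in B$ with $a^*ba=1$. Such an algebra has the following properties.
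\begin{enumerate}
\item It has real rank zero (\cite{zhang}). So each $\sigma$-unital hereditary subalgebra has an approximate unit which is an increasing sequence of projections (\cite{bp}).
\item Nonzero projections with the same class in $K_0(B)$ are Murray--von Neumann equivalent, and each nonzero projection has nonzero proper subprojections of every class in $K_0(B)$ (\cite{cuntz}).
\end{enumerate}

\section{Adjoining free isometries}\label{onestep}

Let $\psi$ be a state on a unital C*-algebra $T\subseteq\B(K)$, and let $e_0,e_1,e_2$ be the standard basis of $\C^3$. Consider the Hilbert space
\[\bigoplus_{n\geq0}(H_\psi\otimes\C^3)^{\otimes n}\otimes K.\]
Let $T$ act on the leftmost tensor factor of each summand, that is on $K$ if $n=0$ and on $H_\psi$ if $n>0$. Define isometries $s_0,s_1,s_2$ by $s_j\eta=\xi_\psi\otimes e_j\otimes\eta$. Then
\begin{equation}\label{relation}
s_i^*bs_j=\delta_{ij}\psi(b)1\qquad\text{for } b\in T.
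\end{equation}
We put
\[T^\psi=C^*(T,s_0,s_1,s_2)\qquad\text{and}\qquad y=s_1+\tfrac12s_2^*.\]

Suppose that $R$ is a unital C*-subalgebra of $T^\psi$, or of some larger algebra, such that $s_i^*Rs_j\subseteq\C1$ for all $i,j$. A \emph{reduced word over $R$} is a product
\[b_0s_{i_1}b_1\cdots s_{i_k}b_k\,s_{j_1}^*b_{k+1}\cdots s_{j_l}^*b_{k+l},\qquad k,l\geq 0,\quad k+l\geq1,\]
with all $b_m\in R$. We will use two facts about such words throughout.
\begin{itemize}
\item $C^*(R,s_0,s_1,s_2)$ is the closed span of $R$ and the reduced words over $R$. Indeed, each subword $s_i^*bs_j$ of an arbitrary word can be replaced by a scalar.
\item Every reduced word begins with $bs_j$ or ends with $s_j^*b$, for some $b\in R$ and some $j$.
\end{itemize}
In particular, compression to the summand $K$ annihilates the reduced words over $T$. So it defines a conditional expectation $E:T^\psi\to T$, which maps $C^*(R,s_0,s_1,s_2)$ onto $R$ whenever $R\subseteq T$.

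Only $s_0$ and $y$ will belong to our algebras. The isometry $s_0$ serves to make them purely infinite. The role of $y$ is explained by the next result.

\begin{proposition}\label{right}
Let $B\subseteq T$ and $B^+=C^*(B,s_0,y)$. Let $(\pi,H,\xi)$ be the GNS triple of the state $\psi\circ E$ on $B^+$. Then there is $r\in\pi(B^+)'$ such that
\begin{enumerate}
\item $r$ is bounded below and is not invertible,
\item a vector $\eta$ in the closure of $\pi(B)\xi$ satisfies $r\eta=2\pi(y^*)\eta$ if and only if $\eta\in\C\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\varphi=\psi|B$, $\Omega=\xi_\varphi$, $F_n=(H_\varphi\otimes\C^3)^{\otimes n}\otimes H_\varphi$ and $F=\bigoplus_{n\geq0}F_n$. Let $B$ act on the leftmost factor, and define isometries on $F$ by
\[S_j\eta=\Omega\otimes e_j\otimes\eta,\qquad R_j\eta=\eta\otimes e_j\otimes\Omega.\]
Put $Y=S_1+\frac12S_2^*$.

The $S_j$ satisfy \eqref{relation} for $b\in B$, and the vector state of $\Omega\in F_0$ vanishes on reduced words in them. So this vector state takes the same value on a $*$-polynomial in $B,S_0,Y$ as $\psi\circ E$ takes on the corresponding polynomial in $B,s_0,y$. Moreover, $\Omega$ is cyclic for these polynomials. Indeed, the cyclic subspace contains $F_0$. If it contains $F_0,\dots,F_n$, then for $\eta\in F_n$ it contains
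\[S_0\eta,\qquad S_1\eta=Y\eta-\tfrac12S_2^*\eta,\qquad S_2\eta=2Y^*\eta-2S_1^*\eta,\]
and the vectors $bS_j\eta$ with $b\in B$ span a dense subspace of $F_{n+1}$. We may therefore assume that $H=F$, $\xi=\Omega$, $\pi(s_0)=S_0$ and $\pi(y)=Y$.

Each $R_j$ commutes with $B$ and with each $S_i$. It commutes with $S_i^*$ on $F_n$ for $n\geq1$, while for $\eta\in F_0$ we have $S_i^*R_j\eta=\delta_{ij}\langle\eta,\Omega\rangle\Omega$ and $S_i^*\eta=0$. So if $Q$ is the projection onto $\C\Omega$, then
\[[S_i,R_j]=[S_i^*,R_j^*]=0,\qquad[S_i^*,R_j]=\delta_{ij}Q,\qquad[S_i,R_j^*]=-\delta_{ij}Q.\]
Let $r=R_2+\frac12R_1^*$. These relations show that $r$ commutes with $B$, $S_0$, $S_0^*$ and $Y^*=S_1^*+\frac12S_2$, and that
\[[Y,r]=\tfrac12[S_1,R_1^*]+\tfrac12[S_2^*,R_2]=0.\]
Hence $r\in\pi(B^+)'$.

Clearly $\|r\eta\|\geq\frac12\|\eta\|$. The operator $R_2^*r=1+\frac12R_2^*R_1^*$ is invertible and $R_2^*$ is not, so $r$ is not invertible. Finally, for $\eta\in F_0$ we have $r\eta=\eta\otimes e_2\otimes\Omega$ and $2Y^*\eta=\Omega\otimes e_2\otimes\eta$, which gives (2).
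\end{proof}

\section{Iterations with countable dependence}

In this section we fix an infinite cardinal $\mu$, a unital C*-algebra $A$ of density at most $\mu$ and a central projection $p\in A^{**}$. We put $\lambda=2^\mu$, so that $\lambda^\omega=\lambda$ and $\lambda$ has uncountable cofinality. The projection $p$ marks the representations of $A$ which are to be preserved. For Theorem \ref{main-embedding} one may take $p=0$.

\begin{definition}
A state $\varphi$ on a C*-algebra $B\supseteq A$ is \emph{admissible} if it is diffuse and $\varphi(b^*pb)=0$ for all $b\in B$.
\end{definition}

Let $z$ be the atomic projection of $B^{**}$ and $c$ the central support of $p$ in $B^{**}$. Then the admissible states on $B$ are exactly the normal states of $B^{**}(1-z)(1-c)$. Our aim is the following.

\begin{theorem}\label{iteration}
Suppose that for every nonzero $a\in A_+$ there is an admissible state $\theta$ on $A$ with $\theta(a)>0$. Then there is a simple purely infinite C*-algebra $B\supseteq A$ of density $\lambda$ such that, with $z$ and $c$ as above,
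\begin{enumerate}
\item $pB^{**}p=A^{**}p$,
\item $B^{**}(1-z)(1-c)$ is a type III factor,
\item if $A$ is separable, then every pure state on $B$ is peaked,
\item if $A$ is exact, then $B$ is exact.
\end{enumerate}
\end{theorem}

We will consider chains $(T_\alpha)_{\alpha\leq\gamma}$ of C*-algebras, where $\gamma\leq\lambda$, of the following form. We have $T_0=A$, $T_{\alpha+1}=T_\alpha^{\psi_\alpha}$ for a state $\psi_\alpha$ on $T_\alpha$, and at limit ordinals we take inductive limits. The operators adjoined at step $\alpha$ are denoted by $s_{\alpha,j}$ and $y_\alpha$, and reduced words in the $s_{\alpha,j}$ are called \emph{$\alpha$-words}. Composing the one-step expectations, and extending by continuity at limits, we get conditional expectations $E_\alpha:T_\gamma\to T_\alpha$ with $E_\alpha E_\beta=E_\alpha$ for $\alpha\leq\beta$.

For $X\subseteq\gamma$ put
\[B_X=C^*(A\cup\{s_{\alpha,0},\,y_\alpha:\alpha\in X\}).\]
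An ordinal is the set of its predecessors, so this defines in particular $B_\alpha\subseteq T_\alpha$, and $E_\alpha$ maps $B_\gamma$ onto $B_\alpha$. We write $\varphi_\alpha=\psi_\alpha|B_\alpha$.

Each $\alpha<\gamma$ will also carry a countable set $D_\alpha\subseteq\alpha$ of steps on which it depends. We call $X\subseteq\gamma$ \emph{$D$-closed} if $D_\alpha\subseteq X$ for all $\alpha\in X$. Ordinals are $D$-closed, and so are unions and intersections of $D$-closed sets.

\begin{definition}\label{lives}
A state $\psi$ on $T_\gamma$ \emph{lives on} a $D$-closed set $X\subseteq\gamma$ if
\[\psi(bs_{\beta,j}s_{\beta,j}^*b^*)=0\]
whenever $Y$ is $D$-closed, $X\subseteq Y\subseteq\gamma$, $\beta\in\gamma\setminus Y$, $b\in B_Y$ and $j\in\{0,1,2\}$.

The data above form an \emph{iteration of length $\gamma$} if, for every $\alpha<\gamma$, the set $D_\alpha$ is $D$-closed, the state $\psi_\alpha$ on $T_\alpha$ lives on $D_\alpha$, and the state $\varphi_\alpha$ on $B_\alpha$ is admissible.
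\end{definition}

In an iteration every countable set $X$ is contained in the countable $D$-closed set $X\cup\bigcup_{\alpha\in X}D_\alpha$. So every countable subset of $B_\gamma$ lies in $B_X$ for a countable $D$-closed $X$. In Lemmas \ref{free}--\ref{pure} we fix an iteration of length $\gamma$. The first of them says that \eqref{relation} holds over all steps which do not depend on the given one, including later steps.

\begin{lemma}\label{free}
If $Y\subseteq\gamma$ is $D$-closed and $\beta\in\gamma\setminus Y$, then
\[s_{\beta,i}^*bs_{\beta,j}=\delta_{ij}\varphi_\beta(E_\beta(b))1\qquad\text{for all }b\in B_Y.\]
\end{lemma}
\begin{proof}
We prove the formula for $b\in B_{Y\cap\alpha}$ by induction on $\alpha\in[\beta,\gamma]$. For $\alpha=\beta$ it is \eqref{relation}, and limit steps follow by continuity. Suppose that it holds for $\alpha$. We may assume that $\alpha\in Y$, so $\alpha>\beta$. The set $Y\cap\alpha$ is $D$-closed, includes $D_\alpha$ and omits $\beta$. Since $\psi_\alpha$ lives on $D_\alpha$, for $b\in B_{Y\cap\alpha}$ and all $i,k$ we get
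\[\|s_{\beta,i}^*bs_{\alpha,k}\|^2=\psi_\alpha(b^*s_{\beta,i}s_{\beta,i}^*b)=0.\]
Thus $s_{\beta,i}^*ws_{\beta,j}=0$ for every $\alpha$-word $w$ over $B_{Y\cap\alpha}$. Also $E_\beta(w)=E_\beta E_\alpha(w)=0$. As $B_{Y\cap(\alpha+1)}$ lies in the closed span of these words and $B_{Y\cap\alpha}$, the formula holds for $\alpha+1$.
\end{proof}

\begin{lemma}\label{extension}
Let $\varphi$ be a state on $B_\gamma$, and let $X$ be a $D$-closed set such that $B_X$ partitions $\varphi$. Then $\varphi$ extends to a state on $T_\gamma$ which lives on $X$. In particular, every diffuse state on $B_\gamma$ extends to a state which lives on a countable set.
\end{lemma}
\begin{proof}
Let $\chi$ be any state on $T_\gamma$ extending $\varphi$. For $k\geq1$ choose a $1/k$-partition $(a_{k,i})_i$ for $\varphi$ in $B_X$ and put $\chi_k=\sum_i\chi(a_{k,i}\,\cdot\,a_{k,i})$. These are positive functionals of norm at most one whose restrictions to $B_\gamma$ converge to $\varphi$. So a weak* cluster point $\psi$ of $(\chi_k)_k$ is a state extending $\varphi$.

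Let $Y,\beta,b,j$ be as in Definition \ref{lives} and put $v=bs_{\beta,j}$. For $a\in B_X$ we have $b^*ab\in B_Y$, so Lemma \ref{free} gives $v^*av=\theta(a)1$, where $\theta(a)=\varphi_\beta(E_\beta(b^*ab))$. By Lemma \ref{estimate}, applied to $B_X\subseteq T_\gamma$, we have $\chi_k(vv^*)\leq\|b\|^2/k$. Hence $\psi(vv^*)=0$. The last assertion follows from Lemma \ref{partitions}.
\end{proof}

\begin{lemma}\label{determined}
Let $\psi$ be a state on $T_\gamma$ which lives on $X$.
\begin{enumerate}
\item $\psi|B_\gamma$ is determined by $X$ and $\psi|B_X$.
\item If $X\subseteq\delta\leq\gamma$, then $\psi=\psi\circ E_\delta$ on $B_\gamma$.
\end{enumerate}
Consequently $B_\gamma$ has at most $\lambda$ diffuse states.
\end{lemma}
\begin{proof}
Let $\beta\in\gamma\setminus X$. The set $Y=X\cup\beta$ is $D$-closed and omits $\beta$. By Lemma \ref{free}, $B_{Y\cup\{\beta\}}$ lies in the closed span of $B_Y$ and the $\beta$-words over $B_Y$. By the Cauchy--Schwarz inequality $\psi$ vanishes on these words. So $\psi|B_{X\cup\beta}$ determines $\psi|B_{X\cup(\beta+1)}$, and (1) follows by induction on $\beta$. If $X\subseteq\delta\leq\beta$, then $Y=\beta$, and we have shown that $\psi=\psi\circ E_\beta$ on $B_{\beta+1}$. Induction gives (2).

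There are at most $\lambda$ countable sets $X\subseteq\gamma$, and for each of them $B_X$ has at most $2^\mu$ states. So the last assertion follows from (1) and Lemma \ref{extension}.
\end{proof}

\begin{lemma}\label{corner}\
\begin{enumerate}
\item $pbp=E_0(b)p$ for all $b\in B_\gamma$.
\item If $\delta\leq\gamma$ and $\varphi$ is an admissible state on $B_\delta$, then $\varphi\circ E_\delta$ is admissible on $B_\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Relation \eqref{relation} extends to the bidual by weak* continuity. So for $\beta<\gamma$ and $b\in B_\beta$ we have
\[\|pbs_{\beta,j}\|^2=\varphi_\beta(b^*pb)=0.\]
Thus $pwp=0$ for every $\beta$-word $w$ over $B_\beta$. It follows that $pbp=pE_\beta(b)p$ for $b\in B_{\beta+1}$, and induction gives (1).

In (2), the state $\varphi\circ E_\delta$ on $B_\gamma$ is diffuse and is partitioned by $B_\delta$, by Lemma \ref{expectation}. By Lemma \ref{extension} it extends to a state $\psi$ which lives on $\delta$. Let $e\in T_\gamma^{**}$ be the support of $\psi$. For $\delta\leq\beta<\gamma$ and $b\in B_\beta$ we have $s_{\beta,j}^*be=0$, so $pwe=0$ for every $\beta$-word $w$ over $B_\beta$. By induction, $pbe=pE_\delta(b)e$ for all $b\in B_\gamma$. Therefore
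\[\psi(b^*pb)=\psi(eb^*pbe)=\varphi(E_\delta(b)^*pE_\delta(b))=0.\qedhere\]
\end{proof}

\begin{lemma}\label{pure}
If $X$ is $D$-closed, then every minimal projection $P$ of $B_X^{**}$ is minimal in $B_\gamma^{**}$.
\end{lemma}
\begin{proof}
We show that $PB_{X\cup\beta}P=\C P$ by induction on $\beta\leq\gamma$. The only step which needs an argument is from $\beta$ to $\beta+1$ when $\beta\notin X$. Put $Y=X\cup\beta$, so that $P$ is minimal in $B_Y^{**}$. For $b\in B_Y$ the element $b^*Pb$ is a scalar multiple of a minimal projection of $B_Y^{**}$. The state $\varphi_\beta\circ E_\beta$ on $B_Y$ is diffuse by Lemma \ref{expectation}, so it vanishes on $b^*Pb$. Now Lemma \ref{free}, extended to $B_Y^{**}$, yields $Pbs_{\beta,j}=0$. Hence $PwP=0$ for every $\beta$-word $w$ over $B_Y$, and so $PB_{Y\cup\{\beta\}}P=\C P$.
\end{proof}

We now assume the hypothesis of Theorem \ref{iteration} and choose the states.

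\begin{lemma}\label{bookkeeping}
There is an iteration of length $\lambda$ such that every admissible state $\varphi$ on $B_\lambda$ satisfies $\varphi=\varphi_\alpha\circ E_\alpha$ for unboundedly many $\alpha<\lambda$.
\end{lemma}
\begin{proof}
Fix a map $\alpha\mapsto(\gamma(\alpha),\eta(\alpha))$ from $\lambda$ to $\lambda\times\lambda$ which satisfies $\gamma(\alpha)\leq\alpha$ and takes each value unboundedly often. Suppose that we have an iteration of length $\alpha<\lambda$. The set of admissible states on $B_\alpha$ is nonempty by Lemma \ref{corner} and has cardinality at most $\lambda$ by Lemma \ref{determined}. List it, possibly with repetitions, as $(\theta_{\alpha,\eta})_{\eta<\lambda}$. The state
\[\varphi_\alpha=\theta_{\gamma(\alpha),\eta(\alpha)}\circ E_{\gamma(\alpha)}\]
on $B_\alpha$ is admissible by Lemma \ref{corner}. By Lemma \ref{extension} it extends to a state $\psi_\alpha$ on $T_\alpha$ which lives on a countable $D$-closed set $D_\alpha\subseteq\alpha$. This gives an iteration of length $\alpha+1$ and completes the recursion.

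Let $\varphi$ be admissible on $B_\lambda$. Since $\lambda$ has uncountable cofinality, $B_\gamma$ partitions $\varphi$ for some $\gamma<\lambda$. Then $\varphi|B_\gamma$ is admissible by Lemma \ref{partitions}, say $\varphi|B_\gamma=\theta_{\gamma,\eta}$. By Lemmas \ref{extension} and \ref{determined} we have $\varphi=\varphi\circ E_\gamma$. So $\varphi=\varphi_\alpha\circ E_\alpha$ whenever $(\gamma(\alpha),\eta(\alpha))=(\gamma,\eta)$.
\end{proof}

Fix an iteration as in Lemma \ref{bookkeeping}.

\begin{proposition}\label{infinite-factor}
If $\varphi$ is an admissible state on $B_\lambda$, then $\pi_\varphi(B_\lambda)'$ is an infinite factor.
\end{proposition}
\begin{proof}
Write $\pi=\pi_\varphi$ and $\xi=\xi_\varphi$, and let $H_\alpha$ be the closure of $\pi(B_\alpha)\xi$. As $\lambda$ has uncountable cofinality, $H_\varphi=\bigcup_{\alpha<\lambda}H_\alpha$. Let $t$ be in the centre of $\pi(B_\lambda)'$, and choose $\alpha$ such that $t\xi\in H_\alpha$ and $\varphi=\varphi_\alpha\circ E_\alpha$.

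Proposition \ref{right}, applied to $B_\alpha\subseteq T_\alpha$, gives an operator $r$ on $H_{\alpha+1}$ which commutes with $B_{\alpha+1}$. Since $\varphi=\varphi\circ E_{\alpha+1}$, Lemma \ref{expectation} extends it to $\iota(r)\in\pi(B_\lambda)'$. The operator $t$ commutes with both $\iota(r)$ and $\pi(y_\alpha^*)$, so
\[r(t\xi)=\iota(r)t\xi=tr\xi=2t\pi(y_\alpha^*)\xi=2\pi(y_\alpha^*)(t\xi).\]
By Proposition \ref{right}(2) we have $t\xi\in\C\xi$. As $\xi$ is cyclic, $t$ is a scalar. So $\pi(B_\lambda)'$ is a factor. It is infinite because it contains the nonunitary isometry $\iota(r(r^*r)^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iteration}]
We first verify (1)--(4) for $B_\lambda$ and then pass to a simple quotient. Item (1) follows from Lemma \ref{corner}.

For (2) let $q=(1-z)(1-c)\in B_\lambda^{**}$ and $M=B_\lambda^{**}q$. Admissible states exist, so $M\neq0$. If $M$ had a nontrivial central projection, a normal state taking the value $\frac12$ on it would contradict Proposition \ref{infinite-factor}. So $M$ is a factor. If $M$ had a nonzero finite projection, it would have a normal state $\varphi$ with finite support $e$. The commutant of $\pi_\varphi(M)$ is anti-isomorphic to $eMe$, so it would be finite, which again contradicts Proposition \ref{infinite-factor}. Hence $M$ is of type III.

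For (3) we begin with a closing-off argument as in \cite{aw}. Let $x$ be a pure state on $B_\lambda$ with GNS triple $(\pi,H,\xi)$, and let $Q$ be the projection onto $\C\xi$. By Kaplansky's density theorem $Q$ is in the strong closure of the image of the unit ball of $B_\lambda$. So we can choose countable $D$-closed sets $X_0\subseteq X_1\subseteq\cdots$ such that, on the separable space $\pi(B_{X_n})\xi$, the operator $Q$ is a pointwise limit of contractions from $\pi(B_{X_{n+1}})$. Let $X=\bigcup_nX_n$. In the GNS representation of $x|B_X$ the projection onto the cyclic vector belongs to the bicommutant, so $x|B_X$ is pure. Since $B_X$ is separable, the support $P$ of $x|B_X$ is the strong limit of $(h^n)_n$ for a positive contraction $h\in B_X$. By Lemma \ref{pure}, $P$ is minimal in $B_\lambda^{**}$. As $x(P)=1$, it is the support of $x$.

For (4) note that, by \eqref{relation}, the map $(\pi_\psi(a)\xi_\psi\otimes e_j)\otimes b\mapsto as_jb$ is a representation of the C*-correspondence $(H_\psi\otimes\C^3)\otimes T$ over $T$. So $T^\psi$ is a quotient of the Toeplitz algebra of this correspondence, which is exact if $T$ is exact (\cite[Theorem 7.1]{katsura}). Exactness passes to quotients, inductive limits and subalgebras (see \cite{bo}). Thus $T_\lambda$ and $B_\lambda$ are exact if $A$ is.

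Now put $J=\{b\in B_\lambda: bq=0\}$ and $B=B_\lambda/J$. If $b\in J_+$, then $\theta(E_0(b))=0$ for every admissible state $\theta$ on $A$, by Lemma \ref{corner}(2). By the hypothesis, $E_0(b)=0$. It follows that $J\cap A=0$, and that $Jp=0$ by Lemma \ref{corner}(1). Thus $A$ embeds into $B$, and $B^{**}$ is a central summand of $B_\lambda^{**}$ which contains $c$ and $q$. Therefore (1)--(4) hold for $B$.

If $b\in B_\lambda\setminus J$ is positive, there is an admissible $\varphi$ with $\varphi(b)>0$. Choose $\alpha$ such that $b\in B_\alpha$ and $\varphi=\varphi_\alpha\circ E_\alpha$. Then $s_{\alpha,0}^*bs_{\alpha,0}=\varphi(b)1$. Since $B\neq\C$ by (2), $B$ is simple and purely infinite.

Finally, the density of $B$ is clearly at most $\lambda$. An admissible state of the form $\theta\circ E_0$ vanishes on $J$ and on $s_{\alpha,0}^*s_{\beta,0}$ for $\alpha\neq\beta$. So the images of the isometries $s_{\alpha,0}$ are at mutual distances at least $\sqrt2$, and the density is $\lambda$.
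\end{proof}

\section{Identifying irreducible representations}

The unitaries in the next proof are those of Tanaka (\cite{tanaka}), who adjoins them to the CAR algebra. He finds the required partial isometries by means of the homogeneity of the pure state space of a separable algebra. Our algebra is not separable, so we use $K$-theory instead, and we follow the effect of the construction on the whole bidual.

\begin{proposition}\label{gluing}
Let $B$ be a simple, unital, purely infinite C*-algebra all of whose pure states are peaked. Let $z_0$ be a nonzero central projection of $B^{**}$ below the atomic projection. Then there is a simple unital C*-algebra $C\supseteq B$ of density at most $|B|$ such that
\[C^{**}\cong\B(H)\oplus B^{**}(1-z_0)\]
for a nonzero Hilbert space $H$.
\end{proposition}
\begin{proof}
Write $B^{**}z_0=\prod_{i\in I}\B(H_i)$ and put $H=\bigoplus_{i\in I}H_i$. We regard $B^{**}$ as a von Neumann subalgebra of
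\[W=\B(H)\oplus B^{**}(1-z_0).\]
It contains the centre of $W$. Choose unit vectors $\xi_i\in H_i$, and let $P_i\in B^{**}$ be the projection onto $\C\xi_i$. Each $P_i$ is the strong limit of $(h_i^n)_n$ for a positive contraction $h_i\in B$. In particular $|I|\leq|B|$.

We claim that there are projections $1=p_{i,0}>p_{i,1}>\cdots$ in $B$ with infimum $P_i$ such that $[p_{i,n}]=0$ in $K_0(B)$ for $n\geq1$. By Section \ref{prelim-pi}, the hereditary subalgebra generated by $1-h_i$ has an increasing approximate unit of projections $(1-q_n)_{n\geq1}$. Then $(q_n)_n$ decreases to $P_i$. As $B$ has no minimal projections, $P_i\notin B$, so we may assume that the sequence is strictly decreasing. Choose a nonzero proper subprojection $f_n\in B$ of $q_n-q_{n+1}$ with $[f_n]=-[q_{n+1}]$. The projections $p_{i,n}=q_{n+1}+f_n$ are as claimed.

Fix $o\in I$. The projections $p_{o,n}-p_{o,n+1}$ and $p_{i,n}-p_{i,n+1}$ are nonzero and have the same class. So they are the initial and final projections of a partial isometry $v_{i,n}\in B$. For $i=o$ we take $v_{o,n}=p_{o,n}-p_{o,n+1}$. The strong sum $v_i=\sum_{n\geq0}v_{i,n}\in B^{**}$ is a partial isometry from $1-P_o$ to $1-P_i$. Let $w_i\in\B(H)$ be the rank one partial isometry sending $\xi_o$ to $\xi_i$. Then $u_i=v_i+w_i$ is a unitary in $W$ and
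\begin{equation}\label{shells}
u_i(1-p_{o,n})=\sum_{m<n}v_{i,m}\in B.
\end{equation}
Put $C=C^*(B\cup\{u_i:i\in I\})\subseteq W$. The weak closure of $C$ contains $B^{**}$ and all $w_i$, so it is $W$. To prove that $C^{**}\cong W$ it remains to show that every unital representation $\rho$ of $C$ on a Hilbert space $K$ extends to a normal representation of $W$.

Let $\sigma$ be the normal extension of $\rho|B$ to $B^{**}$. Applying $\rho$ to \eqref{shells} and taking strong limits, we get $\rho(u_i)\sigma(1-P_o)=\sigma(v_i)$. Since $\rho(u_i)$ is unitary, $V_i=\rho(u_i)-\sigma(v_i)$ is a partial isometry from $\sigma(P_o)$ to $\sigma(P_i)$. Normal representations of $\B(H_i)$ are multiples of the identity representation, so
\[\sigma(z_0)K=\bigoplus_{i\in I}H_i\otimes K_i,\qquad\sigma(P_i)K=\xi_i\otimes K_i\]
for some Hilbert spaces $K_i$. Use $V_i$ to identify $K_i$ with $K_o$. Then $\sigma(z_0)K=H\otimes K_o$, $V_i=w_i\otimes1$, and $\sigma(a)=a\otimes1$ for $a\in B^{**}z_0$. Hence
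\[\bar\rho(a\oplus m)=(a\otimes1)\oplus\sigma(m),\qquad a\in\B(H),\ m\in B^{**}(1-z_0),\]
is a normal representation of $W$ which extends $\sigma$ and sends $u_i$ to $\rho(u_i)$. So it extends $\rho$.

To see that $C$ is simple, let $J$ be a proper closed ideal, and let $\rho$ be the quotient map followed by the universal representation of $C/J$. As $B$ is simple and unital, it embeds into $C/J$. So every state of $B$ is a vector state of $\rho|B$, and $\sigma$ is faithful on $B^{**}$. The kernel of $\bar\rho$ is generated by a central projection of $W$. This projection lies in $B^{**}$, so it is zero. Hence $J=0$.
\end{proof}

\section{C*-algebras without type II representations}

The hypothesis of Theorem \ref{iteration} is arranged by passing to continuous functions on an interval. Let $\mathrm{ev}_t$ denote evaluation at $t$.

\begin{lemma}\label{interval}
Let $A=C([0,1],R)$ for a unital C*-algebra $R$, and let $g\in A$ be given by $g(t)=t(1-t)1$. If $p\in A^{**}$ is a central projection with $pg=0$, then $A$ and $p$ satisfy the hypothesis of Theorem \ref{iteration}.
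\end{lemma}
\begin{proof}
For a state $\chi$ on $R$ put $\theta(a)=\int_0^1\chi(a(t))\,dt$. Every nonzero $a\in A_+$ satisfies $\theta(a)>0$ for a suitable $\chi$. The GNS representation of $\theta$ acts on $L^2[0,1]\otimes H_\chi$ and generates $L^\infty[0,1]\,\bar\otimes\,\pi_\chi(R)''$, which has no minimal projections. So $\theta$ is diffuse. The operator $\pi_\theta(g)$ is injective, so $\pi_\theta(p)=0$. Thus $\theta$ is admissible.
\end{proof}

\begin{example}\label{ex-embedding}
A ZFC construction of a simple, unital, purely infinite C*-algebra $B$ which contains a given C*-algebra $A_0$, is exact if $A_0$ is exact, and whose bidual is a direct sum of type I factors and of one type III factor.
\end{example}
\noindent{\it Construction.}
Let $A=C([0,1],\widetilde{A_0})$ and $p=0$. Then $A$ contains $A_0$, and it is exact if $A_0$ is. By Lemma \ref{interval} we may take $B$ as in Theorem \ref{iteration}. Here $c=0$, so $B^{**}(1-z)$ is a type III factor, while $B^{**}z$ is a direct sum of type I factors. For every representation $\pi$ the algebra $\pi(B)''$ is isomorphic to a central summand of $B^{**}$, so it is not of type II.\hfill$\Box$
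\vskip 13pt

\begin{example}\label{ex-prescribed}
A ZFC construction of a C*-algebra $C$ as in Theorem \ref{main-prescribed}, for a given separable C*-algebra $A_0$ and a given von Neumann algebra $N$ with separable predual.
\end{example}
\noindent{\it Construction.}
Let $N_0$ be a separable, weakly dense C*-subalgebra of $N$ containing $1_N$. Put
\[R=\widetilde{A_0}\oplus N_0\qquad\text{and}\qquad A=C([0,1],R).\]
The composition of $\mathrm{ev}_0$ with the projection onto $N_0$ extends to a normal surjection $A^{**}\to N$. So there is a central projection $p_0\in A^{**}$ which it identifies with $1_N$, with $A^{**}p_0\cong N$. In the same way, the composition of $\mathrm{ev}_1$ with the canonical character of $\widetilde{A_0}$ gives a central projection $p_1$ with $A^{**}p_1\cong\C$. These projections are orthogonal, and $p=p_0+p_1$ satisfies the hypothesis of Lemma \ref{interval}. Let $B$ be given by Theorem \ref{iteration} with $\mu=\omega$. It has density and cardinality $2^\omega$, and its pure states are peaked.

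Let $c_0$ and $c_1$ be the central supports of $p_0$ and $p_1$ in $B^{**}$. We have
\[pB^{**}p=A^{**}p_0\oplus\C p_1.\]
So $p_0B^{**}p_0\cong N$, the projection $p_1$ is minimal in $B^{**}$, and $p_0B^{**}p_1=0$. Hence $c_0c_1=0$, $c=c_0+c_1$ and $c_1\leq z$. Put $z_0=z(1-c_0)$. Then $z_0\geq c_1\neq0$ and
\[1-z_0=(1-z)(1-c_0)+c_0=(1-z)(1-c)+c_0.\]
Proposition \ref{gluing} now gives a simple unital C*-algebra $C\supseteq B\supseteq A_0$ of density $2^\omega$ with
\[C^{**}\cong\B(H)\oplus B^{**}(1-z)(1-c)\oplus B^{**}c_0.\]
The second summand is a type III factor by Theorem \ref{iteration}. In the third summand $\widehat N=B^{**}c_0$ the projection $p_0$ has central support $1$, and $p_0\widehat Np_0\cong N$. If $N=0$, then $p_0=0$ and the third summand vanishes.\hfill$\Box$

\end{document}
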